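# How Far Can One Beat Greedy? The Second-Order Term for Semi-Streaming Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assadi, Jiang and Xiang proved that no single-pass semi-streaming algorithm approximates maximum matching within a constant ratio above $1/2$. We strengthen this to ratio $1/2+O((\log\log n)^2/\sqrt{\log n})$, with an explicit trade-off between space and ratio. This is optimal up to the exponent of the logarithm: we give a deterministic single-pass semi-streaming algorithm with ratio $1/2+\Omega(1/\log^2 n)$. The optimal ratio is therefore $1/2+(\log n)^{-\Theta(1)}$. We also improve the best known lower bound for every constant number of passes $p\ge2$. For two passes it drops from $8/9$ to $5/6$.

## 1. Introduction

The edges of a simple $n$-vertex graph $G$ arrive in adversarial order. At the end, the algorithm must output a matching of $G$ from its memory. A semi-streaming algorithm uses $n\cdot\mathrm{polylog}\,n$ bits. We write $\mu(G)$ for the maximum matching size.

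### Previous results

The greedy algorithm has ratio $1/2$ [1]. Single-pass lower bounds ruled out ratios above $2/3$ [2], $1-1/e$ [3] and $1/(1+\ln 2)$ [4]. Assadi, Jiang and Xiang [5] introduced blueprints and reached $(8-2\sqrt{10})/3\approx0.558$.

Their sequel [6] is the state of the art. For every *constant* $\varepsilon>0$, ratio $1/2+\varepsilon$ requires $n^{1+\Omega_\varepsilon(1/\log\log n)}$ bits. This statement gives no rate at which the advantage over greedy must vanish.

On the algorithmic side, a constant advantage is known only with barely subquadratic space [7]. To our knowledge, no semi-streaming algorithm with an inverse-polylogarithmic advantage was known.

For two passes, Konrad and Naidu [8] ruled out ratios above $8/9$. For $p$ passes, Liu, Naidu, Nguyen and Sundaresan [9] ruled out ratios above $1-3^{-p}$.

### New results

**Theorem 1 (lower bound).** There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$. Let $0<\varepsilon\le1/4$, put
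$$\Lambda=\exp\left(\frac{c\,\varepsilon^2}{\ln^2(1/\varepsilon)}\cdot\frac{\ln n}{\ln\ln n}\right),$$
and suppose $\Lambda\ge(\ln n)^4$. For every randomized single-pass algorithm with at most $n\Lambda$ bits, there is an $n$-vertex bipartite input on which it outputs a $(1/2+\varepsilon)$-approximate matching with probability at most $1/\Lambda$.

Constant $\varepsilon$ recovers the theorem of [6]. Taking $\varepsilon=A(\ln\ln n)^2/\sqrt{\ln n}$ gives $\Lambda\ge(\ln n)^{cA^2}$.

**Theorem 2 (algorithm).** There is a deterministic polynomial-time single-pass algorithm with ratio $1/2+\Omega(1/\log^2n)$. It uses $O(n\log^2n)$ bits on bipartite graphs and $O(n\log^3n)$ bits on general graphs.

**Corollary.** Fix $a\ge4$. On bipartite graphs and on general graphs, the best ratio $\alpha(n)$ achievable with constant probability in one pass and $n(\ln n)^a$ bits satisfies
$$\Omega\left(\frac1{\log^2n}\right)\le\alpha(n)-\frac12\le O\left(\frac{(\log\log n)^2}{\sqrt{\log n}}\right).$$

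We do not determine the exact exponent, which lies between $1/2$ and $2$.

**Theorem 3 (several passes).** Fix $p\ge2$ and $\varepsilon>0$. Any $p$-pass algorithm for bipartite matching that achieves ratio
$$1-\frac1{2\cdot3^{p-1}}+\varepsilon$$
with constant probability needs $n^{1+\Omega(1/(\log\log n)^p)}$ bits for infinitely many $n$.

### Ideas and credit

From [6] we take three ideas: giving each vertex a gambler's-ruin walk, pairing vertices by the value and time of the walk's extremum, and using random delays. Pendant edges and random deletions are as in [2], and short displacements in a grid go back to [10].

The new step replaces blueprints and products of Ruzsa–Szemerédi graphs by one Euclidean proximity condition. Concentration of measure and König's theorem then supply the hidden matching. Each step of a walk costs only one scalar coordinate, which gives the rate in Theorem 1.

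The algorithm combines a degree-sum rule, as in Bernstein [11], with the entropy potential of the cut-matching game [12]. Theorem 3 puts our instance at the bottom of the hierarchy of [8, 9], and its induction is modeled on the second proof in [9].

## 2. A hidden vertex cover

Given a vertex set $C$, call a pair of vertices *uncovered* if neither lies in $C$.

**Proposition 4.** Let $M\ge6$ be a multiple of $3$ and let $t\ge2$. There is an integer $T=\Theta(M^2\log^2M\log t)$ with the following property. Put $P=(M+1)T$ and $N_0=MT^{T+1}$, and let $N$ be any multiple of $N_0$.

There are sets $L,R$ of size $N$ and, for each $\sigma\in\{\pm1\}^P$, a set $C\subseteq L\cup R$ and disjoint sets $B_0,\dots,B_{P-1}\subseteq L\times R$ such that:

- **(a)** $B_\tau$ depends only on $\sigma_{\le\tau}$.
- **(b)** For uniform $\sigma$, conditioned on $\sigma_{\le\tau}$, each pair in $B_\tau$ is uncovered with probability at most $1/t$.
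- **(c)** For every $\sigma$, each of $C\cap L$ and $C\cap R$ has size at most $(1/3+2/M)N$.
- **(d)** For every $\sigma$, the uncovered pairs in $\bigcup_\tau B_\tau$ contain a matching of size at least $(2/3-19/M)N$.

It suffices to treat $N=N_0$, since disjoint copies with the same $\sigma$ give the multiples.

### Construction

Set
$$\rho=6\sqrt{\ln M},\qquad h=\rho\sqrt{2\ln t}\ge1,\qquad T=\lceil32M^2h^2\rceil\lceil\log_2M\rceil .$$
Divide $[-1,1]$ into $T$ equal intervals and let $\Gamma$ be the set of their midpoints. The uniform distribution on $\Gamma$ is symmetric and has variance at least $1/4$.

Each of $L$ and $R$ is a copy of the set of tuples
$$x=(s;\,x_{s+1},\dots,x_{s+T}),\qquad s\in\{0,\dots,MT-1\},\quad x_i\in\Gamma .$$
We call $s=s(x)$ the start time. For $s\le\tau\le s+T$, the *height* of $x$ is
$$W_x(\tau)=\tfrac23Mh\pm\sum_{i=s+1}^{\tau}\sigma_ix_i ,$$
with sign $+$ on $L$ and $-$ on $R$.

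A vertex is *alive* at $\tau\in[s,s+T]$ if its height has stayed in $(0,Mh)$ through time $\tau$. It is *free* if its height leaves $(0,Mh)$ by time $s+T$ and the first exit is at the top. Let $C$ be the set of vertices that are not free.

A pair $(x,y)\in L\times R$ is *eligible* at time $\tau$ if both vertices are alive at $\tau$ and
$$W_x(\tau)+W_y(\tau)\le(M-1)h,\qquad \sum_{i=\tau+1}^{\min(s(x),s(y))+T}(x_i-y_i)^2\le\rho^2. \tag{1}$$
Let $B_\tau$ consist of the pairs that are eligible at $\tau$ and at no earlier time. Property (a) is immediate.

### Proof of (b)

Suppose $(x,y)\in B_\tau$ and both vertices are free. Let $\tau'>\tau$ be the earlier of their exit times. At $\tau'$, one height is at least $Mh$ and the other is positive. By (1),
$$\sum_{i=\tau+1}^{\tau'}\sigma_i(x_i-y_i)>h .$$
By the maximal form of Hoeffding's inequality, some partial sum exceeds $h$ with probability at most $e^{-h^2/(2\rho^2)}=1/t$. ∎

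### Walk estimates and proof of (c)

Fix $\sigma$, a side and a start time. For a uniformly random vertex, the increments are independent and uniform on $\Gamma$. Thus the probabilities below depend on none of the fixed data.

First consider this walk without a time limit, started at $z\in(u,v)$. Its steps have size less than $1$, so optional stopping gives
$$\Pr[\text{exit at the top}]\ge\frac{z-u}{v-u+1},\qquad \Pr[\text{exit at the bottom}]\ge\frac{v-z}{v-u+1}. \tag{2}$$

By Wald's second identity, the expected exit time from $(0,Mh)$ is at most $4(Mh+1)^2\le16M^2h^2$, from any start. Apply Markov's inequality to each of $\lceil\log_2M\rceil$ consecutive blocks. The walk then survives $T$ steps with probability at most $1/M$. Hence
$$\Pr[\text{free}]\ge\frac{2Mh/3}{Mh+1}-\frac1M\ge\frac23-\frac2M,$$
which proves (c).

The *level* of a free vertex is the least integer $\ell$ such that its height is at most $\ell h$ at some time before its exit. Thus $1\le\ell\le2M/3$. Let $F(\ell)$ be the probability that a vertex is free with level at most $\ell$. Define
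$$g(a)=\frac a{3(1-a)}\quad(0\le a\le\tfrac23),\qquad g(a)=\frac23\quad(\tfrac23\le a\le1).$$

We claim that $F(\ell)\ge g(\ell/M)-5/M$ for $0\le\ell\le M$. This is clear for $\ell=0$ and for $\ell\ge2M/3$. Otherwise put $a=\ell/M$. By (2), the unlimited walk leaves $(\ell h,Mh)$ at the bottom and then leaves $(0,Mh)$ at the top with probability at least
$$\frac{Mh/3}{(M-\ell)h+1}\cdot\frac{\ell h-1}{Mh+1}\ge\frac{a-1/M}{3(1-a)}\left(1-\frac4M\right)\ge g(a)-\frac4M .$$
The time limit costs at most another $1/M$, which proves the claim.

The function $g$ is $3$-Lipschitz, and $g(a)+g(1-a)\ge2/3$ by the AM–GM inequality. Therefore
$$F(j)+F(M-2-j)\ge\frac23-\frac{16}M\qquad(0\le j\le M-2). \tag{3}$$

### Proof of (d)

**Lemma 5.** Let $d\le T$. If $U,V\subseteq\Gamma^d$ both have density at least $M^{-2}$, then some $u\in U$ and $v\in V$ satisfy $\|u-v\|_2\le\rho$.

*Proof.* Under the standard Gaussian measure, a $1$-Lipschitz function exceeds its mean by $r$ with probability at most $e^{-r^2/2}$, and likewise for the lower tail [13, Theorem 5.6]. The same holds for the uniform measure on $[-1,1]^d$. Indeed, that measure is the image of the Gaussian under the coordinatewise map $2\Phi-1$, which is $1$-Lipschitz. Here $\Phi$ is the normal distribution function.

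Let $U',V'$ be the unions of the grid cells centred at points of $U,V$, and let $f=\mathrm{dist}(\cdot,U')$. Since $f$ vanishes on a set of measure at least $M^{-2}$, the lower tail gives $\mathbb Ef\le2\sqrt{\ln M}$. The upper tail then gives $\mathrm{dist}(U',V')\le4\sqrt{\ln M}$.

Every point of a cell is within $\sqrt d/T\le1$ of its centre, and $4\sqrt{\ln M}+2\le\rho$. ∎

Let $L(\tau,\ell)$ be the class of free left vertices of level $\ell$ whose height is first at most $\ell h$ at time $\tau$. These vertices are alive at $\tau$. Define $R(\tau,\ell)$ in the same way. For $T\le\tau<MT$, all the start times $\tau-T,\dots,\tau$ occur. Summing over them gives
$$|L(\tau,\ell)|=|R(\tau,\ell)|=T^T\bigl(F(\ell)-F(\ell-1)\bigr). \tag{4}$$

Let $Z$ be any vertex cover of the uncovered pairs in $\bigcup_\tau B_\tau$. By König's theorem it suffices to bound $|Z|$ from below.

Call a class with time $\tau$ *exposed* if there is a prefix $(s;x_{s+1},\dots,x_\tau)$ such that at least an $M^{-2}$ fraction of its extensions lie in the class and outside $Z$.

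**If $L(\tau,\ell)$ and $R(\tau,\ell')$ are both exposed, then $\ell+\ell'\ge M$.** Project the two witnessing sets of extensions onto their common coordinates after $\tau$. Both projections have density at least $M^{-2}$. By Lemma 5, the classes contain vertices $x,y\notin Z$ satisfying the second condition in (1). If $\ell+\ell'\le M-1$, they also satisfy the first. Then $(x,y)$ is an eligible pair of free vertices missed by $Z$, a contradiction.

Consequently, for each $\tau$ there is $j\in\{0,\dots,M-2\}$ such that all left classes of level at most $j$ and all right classes of level at most $M-2-j$ are unexposed. Take $j+1$ to be the least exposed left level, or $j=M-2$ if there is none. By (3) and (4), the unexposed classes contain at least
$$(M-1)T\cdot T^T\left(\frac23-\frac{16}M\right)\ge\left(\frac23-\frac{17}M\right)N_0$$
vertices.

Now fix a side and a level $\ell$. The prefixes that end when the height is first at most $\ell h$ have disjoint sets of extensions. So the unexposed classes of this side and level contain at most $N_0/M^2$ vertices outside $Z$. Over all sides and levels, this is at most $2N_0/M$.

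Thus $|Z|\ge(2/3-19/M)N_0$. This proves (d) and Proposition 4. ∎

## 3. The single-pass lower bound

### The base instance

Choose $\sigma$ uniformly. Form $E_\tau\subseteq B_\tau$ by keeping each pair independently with probability $1-1/M$. Stream the batches $E_0,\dots,E_{P-1}$, each in lexicographic order.

Add $\lfloor(1/3+2/M)N\rfloor$ spare vertices to each side. End the stream with *pendant edges* that match $C$ to distinct spare vertices by a fixed rule.

The matching in (d) has at most $N$ edges. By Hoeffding's inequality, at most $2N/M$ of them are deleted, except with probability $e^{-2N/M^2}$. Outside that event,
$$\mu(G)\ge|C|+\left(\frac23-\frac{21}M\right)N. \tag{5}$$

### What an algorithm can output

We state the next lemma generally, for reuse in Section 5. Suppose a random variable $\omega$ determines disjoint sets of pairs $B_0,\dots,B_{P-1}$ and a final stream segment disjoint from them. Sample the batches $E_\tau$ as above and stream them before that segment.

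**Lemma 6.** Fix a deterministic $p$-pass algorithm with $S$ bits. Let $0<\theta<1$ and $k=\lceil M\ln(4/\theta)\rceil$. There are sets $K_\tau\subseteq B_\tau$ of size at most $4kpS/\theta$ such that:

1. $K_\tau$ depends only on $B_\tau$ and the memory states just before and after batch $\tau$ in each pass.
2. Except with probability $\theta+P2^{-pS}$, the output either contains a non-edge or has fewer than $k$ pairs in each $B_\tau\setminus K_\tau$.

*Proof.* Let $\mathcal A_\tau$ be the set of values of $E_\tau$ that produce the $p$ observed state transitions across batch $\tau$. Call $\tau$ *typical* if $\mathcal A_\tau$ has probability at least $2^{-2pS}$ under the sampling distribution.

Once $\omega$ and the other batches are fixed, the $p$ outgoing states determine the incoming ones. So there are at most $2^{pS}$ possibilities for $\mathcal A_\tau$, and $\tau$ is atypical with probability at most $2^{-pS}$. For atypical $\tau$, put $K_\tau=\emptyset$.

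For typical $\tau$, choose by a fixed rule a maximal family of disjoint $k$-sets $Y_1,\dots,Y_r\subseteq B_\tau$ with $\Pr[Y_i\subseteq E_\tau\mid\mathcal A_\tau]\ge\theta$. Let $K_\tau$ be their union.

Let $X$ count the $Y_i$ contained in $E_\tau$. Without the conditioning, these containments are independent, and each has probability $(1-1/M)^k\le\theta/4$. By Jensen's inequality,
$$2^{\theta r}\le\mathbb E[2^X\mid\mathcal A_\tau]\le2^{2pS}(1+\theta/4)^r\le2^{2pS+\theta r/2}.$$
Hence $r\le4pS/\theta$, which gives the size bound.

Now condition on $\omega$ and on all states at batch boundaries. The output is then fixed. The batches are independent, with $E_\tau$ conditioned only on $\mathcal A_\tau$. Suppose the output has $k$ pairs in $B_\tau\setminus K_\tau$ for some typical $\tau$. By maximality, these pairs are all present with probability less than $\theta$. ∎

### Proof of Theorem 1

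Set
$$M=3\lceil11/\varepsilon\rceil,\qquad t=\Lambda^4,\qquad\theta=\frac1{4\Lambda},\qquad S=\lceil n\Lambda\rceil .$$
Then $T=O(c\ln n/\ln\ln n)$. Choose $c\le1$ so that $T\le\ln n/(2\ln\ln n)$.

The assumption $\Lambda\ge(\ln n)^4$ gives $M\le\sqrt{\ln n}$ for large $n$. Hence $N_0\le n^{1/2+o(1)}$ and $PkM=O((\ln n)^{7/2})=o(\Lambda)$. Choose a multiple $N$ of $N_0$ in $[n/8,n/4]$, and pad the base instance to $n$ vertices with isolated vertices.

By averaging, it suffices to bound the success probability of a deterministic algorithm on this distribution. Apply Lemma 6 with $p=1$.

The set $K_\tau$ is determined by $\sigma_{\le\tau}$ and $E_0,\dots,E_\tau$, which are jointly independent of $\sigma_{>\tau}$. By (b), the expected number of uncovered pairs in $\bigcup_\tau K_\tau$ is at most $4PkS/(\theta t)$. Since $S\le16N\Lambda$, this number exceeds $N/M$ with probability at most
$$\frac{256\,PkM}{\Lambda^2}\le\frac1{4\Lambda}.$$

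This event, the exception in Lemma 6, and the failure of (5) have total probability at most $1/\Lambda$. Outside them, any valid output matching $Y$ satisfies
$$|Y|\le|C|+N/M+Pk\le|C|+2N/M .$$
By (c) and (5), $\mu(G)\ge2|C|-25N/M$. Also $\mu(G)\ge N/2$, because $M\ge132$. Therefore
$$|Y|\le\left(\frac12+\frac{29}M\right)\mu(G)<\left(\frac12+\varepsilon\right)\mu(G).\qquad∎$$

## 4. Beating greedy

Notation in this section is independent of the previous sections.

### The algorithm for bipartite graphs

Let $\beta=\lceil200\ln n\rceil$. The algorithm keeps a subgraph $H$ with degrees $d_v$. Each vertex $v$ has an implicit probability distribution $\pi_v$ on the vertices, initially the point mass at $v$.

We use a test that declares a pair $u,v$ *far* or *near*, with the following guarantee in total variation distance:
$$\text{far}\ \Rightarrow\ \mathrm{TV}(\pi_u,\pi_v)\ge\tfrac15,\qquad\text{near}\ \Rightarrow\ \mathrm{TV}(\pi_u,\pi_v)\le\tfrac14 .$$

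> Keep an arriving edge $uv$ if either
>
> **(i)** $d_u+d_v\le\beta-2$, or
>
> **(ii)** $d_u+d_v\in\{\beta-1,\beta\}$, both degrees are below $\beta$, and the pair is far.
>
> When $uv$ is kept, replace both $\pi_u$ and $\pi_v$ by $(\pi_u+\pi_v)/2$. At the end, output a maximum matching of $H$.

**Implementation.** All degrees stay at most $\beta$. We store only the kept edges in arrival order, using $O(n\log^2n)$ bits.

The vector $\pi_u$ is a row of a product of averaging matrices. To compute it, start from the indicator of $u$ and go through the stored edges in reverse, averaging the two coordinates of each edge. Averaging does not increase $\ell_1$ error. So $O(\log n)$ bits per coordinate suffice to compute the distance within $1/40$, and comparing the result with $9/40$ gives the test.

**Proposition 7.** If $G$ is bipartite, then $\mu(G)\le(2-\eta)\mu(H)$, where $\eta=1/(\beta(\beta+4))$.

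*Proof.* Put $\nu=\mu(H)$. Call a vertex *intermediate* if its final degree satisfies $0<d_v<\beta$, and let $Q$ count these vertices. We show that $Q$ is large and that each intermediate vertex yields a gain over greedy.

**Step 1: there are many intermediate vertices.** Let $n'\ge2\nu$ be the number of non-isolated vertices of $H$. Let $f$ be the number of edges kept by rule (ii).

Consider the sum of the entropies of the $\pi_v$, in nats. It starts at $0$ and ends at most $n'\ln n$. Replacing $\pi_u,\pi_v$ by their average $\bar\pi$ increases it by
$$\mathrm{KL}(\pi_u\|\bar\pi)+\mathrm{KL}(\pi_v\|\bar\pi)\ge\mathrm{TV}(\pi_u,\pi_v)^2,$$
by Pinsker's inequality. Thus $f\le25n'\ln n\le\beta n'/8$.

Keeping $uv$ changes $\sum_wd_w(\beta-d_w)$ by $2(\beta-1-d_u-d_v)$, with degrees taken before the insertion. This is at least $2$ under rule (i) and at least $-2$ under rule (ii). Hence
$$\frac{\beta^2}4Q\ \ge\ \sum_wd_w(\beta-d_w)\ \ge\ 2|H|-4f\ \ge\ \beta(n'-Q)-\frac{\beta n'}2 .$$
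Rearranging gives
$$Q\ge\frac{4\nu}{\beta+4}. \tag{6}$$

**Step 2: little probability mass crosses a certain cut.** Let $L,R$ be the two sides of $G$, and let $C$ be a vertex cover of $H$ of size $\nu$. Let $D$ count the edges of $H$ with both ends in $C$.

Consider the cut between $(L\setminus C)\cup(R\cap C)$ and its complement. An edge crosses it exactly when it has zero or two ends in $C$. So exactly $D$ edges of $H$ cross.

Let $r_v$ be the mass that $\pi_v$ puts on the side of the cut not containing $v$. Initially every $r_v$ is $0$. Averaging along a non-crossing edge preserves $r_u+r_v$, and averaging along a crossing edge sets it to $1$. Therefore, at the end,
$$\sum_vr_v\le D. \tag{7}$$

**Step 3: charging.** Fix a maximum matching of $G$, and let $U$ be the set of its edges with no end in $C$. Then $\mu(G)\le\nu+|U|$. We claim that at the end each $uv\in U$ satisfies
$$d_u+d_v+2(r_u+r_v)\ge\beta+\tfrac14\cdot\#\{\text{intermediate ends of }uv\}. \tag{8}$$

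This is immediate if an end has final degree $\beta$, or if the final degrees sum to at least $\beta+1$. Otherwise, since $uv$ was rejected, it was near on arrival and its degree sum was then at least $\beta-1$. At that time the overlap $\sum_w\min(\pi_u(w),\pi_v(w))$ was at least $3/4$.

Suppose $j$ edges at $u$ or $v$ were kept later. Each reduces the overlap by a factor of at most two. Since $uv$ crosses the cut, $r_u+r_v$ is at least the final overlap. So the left side of (8) is at least
$$\beta-1+j+\tfrac32\,2^{-j}\ge\beta+\tfrac12,$$
which proves (8).

Because $C$ covers $H$, we have $\sum_{v\in C}d_v=\sum_{v\notin C}d_v+2D$. With (7) and (8), this gives
$$\beta\nu\ \ge\ \sum_{v\in C}(\beta-d_v)+\sum_{v\notin C}(d_v+2r_v)\ \ge\ \beta|U|+\frac Q4 .$$
The last step uses that each intermediate vertex not on an edge of $U$ contributes at least $1$. By (6), $|U|\le(1-\eta)\nu$. ∎

### General graphs

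The bipartite double cover $\widehat G$ has edges $u_Lv_R$ and $v_Lu_R$ for each edge $uv$ of $G$. Run the algorithm above on $\widehat G$, obtaining $\widehat H$. Let $\eta$ be as in Proposition 7 for $2n$ vertices.

In parallel, with $b=48/\eta$, build a graph $H'$ by keeping each edge of $G$ whose ends both have $H'$-degree below $b$. Let $J$ be the union of $H'$ and the projection of $\widehat H$ to $G$. Output a maximum matching of $J$. The space is $O(n\log^3n)$ bits.

Put $\nu=\mu(J)$. By the Tutte–Berge formula, there is a vertex set $X$ with
$$\nu=|X|+\sum_K\lfloor|K|/2\rfloor,$$
where $K$ ranges over the components of $J-X$. Call $K$ *small* if $|K|\le b/4$, and *large* otherwise. Let $a=\sum_{K\text{ small}}\lfloor|K|/2\rfloor$, and let $r$ be the number of large components. Then $r\le8\nu/b=\eta\nu/6$.

The $H'$-degrees in small components sum to at most
$$b|X|+\sum_{K\text{ small}}|K|(|K|-1)\le b|X|+\frac{ba}2 .$$
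So at most $|X|+a/2$ vertices in small components have $H'$-degree $b$.

Every edge of $G$ touches $X$ or a large component, lies inside a small component, or touches one of these degree-$b$ vertices. Hence
$$\mu(G)\le|X|+\sum_{K\text{ large}}|K|+a+\left(|X|+\frac a2\right)\le2\nu+r-\frac a2. \tag{9}$$

Next, $\widehat H$ is covered by both copies of $X$ together with the left copies of the non-singleton components. This cover has size at most $2\nu+r+a$. Since $\mu(\widehat G)\ge2\mu(G)$, Proposition 7 gives
$$\mu(G)\le(2-\eta)\nu+r+a. \tag{10}$$

Adding twice (9) to (10) yields $3\mu(G)\le(6-\eta)\nu+3r$. Thus $\mu(G)\le(2-\eta/6)\nu$, which proves Theorem 2. ∎

## 5. Several passes

We use the Ruzsa–Szemerédi graphs of [2], in the form stated in [9, Section 2]:

> For every small constant $\gamma>0$ and all large $m$, there is a bipartite graph with $m$ vertices per side whose edges split into $m^{\Omega_\gamma(1/\log\log m)}$ induced matchings of size $\lfloor(1/2-\gamma)m\rfloor$.

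Fix a large $M$ and a small $\gamma$. Let $t\to\infty$, $N=N_0$ and $q=p-1$. Implied constants may depend on $M,\gamma,p$.

### The instance

Let $m_q\le(4/3+2/M)N$ be the number of vertices per side of the base instance. For $i=q,\dots,1$, choose a graph $Q_i$ as above, with $N_i$ vertices per side and $t_i\ge m_i^6$ induced matchings of size $r_i$. Put $m_{i-1}=(2N_i-r_i)m_i$.

We can take $\log N_i=O(\log m_i\log\log m_i)$. With $n=2m_0$ and $R_i=r_1\cdots r_i$, we then have
$$n=\Theta(R_im_i)\ \text{ for every }i,\qquad t=n^{\Omega(1/(\log\log n)^p)}.$$

A *node* of depth $i$ is a tuple $(e_1,\dots,e_i)$, where $e_j$ is an edge of $Q_j$. Nodes of depth $q$ are *terminals*. Each terminal $a$ receives an independent base instance $G(a)$, with signs $\sigma^a$.

Each node $a$ of depth $i-1<q$ receives an independent uniform *selector* $J(a)\in[t_i]$. Its graph $G(a)$ is built as follows.

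1. Replace each vertex of $Q_i$ by a cloud of $m_i$ vertices.
2. For each edge $e$ of $Q_i$, place $G(a,e)$ between the two clouds of $e$.
3. Attach a pendant edge, leading to a new vertex, to every vertex in a cloud missed by the $J(a)$-th induced matching.

The input $G$ is the graph of the root. It is simple and bipartite, with $m_0$ vertices per side.

A node is *selected* if each $e_j$ lies in matching $J(e_1,\dots,e_{j-1})$. There are $R_i$ selected nodes at depth $i$, and their graphs are vertex-disjoint.

Let $C^*$ consist of the missed clouds of all selected non-terminals and the sets $C$ of all selected terminals. By inducedness, every edge missed by $C^*$ is an uncovered pair in a selected terminal. Using the pendant edges of $C^*$ as in (5), with probability $1-o(1)$,
$$\mu(G)\ge|C^*|+\left(\frac23-\frac{21}M\right)NR_q. \tag{11}$$

The stream consists of blocks $q,q-1,\dots,0$, in that order. Block $q$ contains batch $0$ of all terminals, then batch $1$ of all terminals, and so on, followed by the terminals' pendant edges. Block $i<q$ contains the pendant edges added at depth $i$.

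### The selected signs stay hidden

Fix a deterministic $p$-pass algorithm with $S=\lceil n\sqrt t\rceil$ bits. Let $\Pi_i$ list the memory states at the ends of the blocks during the first $i$ passes. It has at most $p^2S$ bits.

The random choices underlying different blocks are independent. By the rectangle property of protocols, they remain independent given any prefix of this list. Moreover, the conditional law of a block changes only when the state at the end of that block is revealed.

Fix $\tau$. Let $X$ consist of the signs $\sigma^a_{\le\tau}$ and the batches $0,\dots,\tau$ of all terminals. Define $\delta(a)$ as the total variation distance from uniform of:

- $J(a)$ given $\Pi_i$, if $a$ has depth $i<q$;
- $\sigma^a_{>\tau}$ given $(\Pi_q,X)$, if $a$ is a terminal.

Mutual information is superadditive over independent variables. With Pinsker's inequality, this gives, at each depth $i$,
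$$\mathbb E\sum_{a\text{ of depth }i}\delta(a)^2\le p^2S. \tag{12}$$

Let $u_i$ be the expected average of $\delta(a)$ over the selected nodes of depth $i$. Then $u_0=0$. We claim that
$$u_i\le u_{i-1}+\sqrt{\frac{p^2S}{t_iR_i}}\qquad(1\le i\le q). \tag{13}$$

Condition on the list through block $i$ of pass $i$, and also on $X$ if $i=q$. This fixes all values of $\delta$ at depths $i-1$ and $i$. Blocks $i-1,\dots,0$ are still independent, with the same laws as given $\Pi_{i-1}$.

So for a node $a$ of depth $i-1$, the selector $J(a)$ is independent of whether $a$ is selected, and its law is within $\delta(a)$ of uniform. Given that $a$ is selected, the expected sum of $\delta$ over its selected children is therefore at most
$$r_i\,\delta(a)+\frac1{t_i}\sum_{b\text{ child of }a}\delta(b).$$
The selected nodes of depth $i-1$ have $t_iR_i$ children in all. Summing over these nodes and applying Cauchy–Schwarz with (12) proves (13).

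For large $t$ we have $\sqrt t\le N\le m_i$. Thus $S/(t_iR_i)=O(m_i^{-4})$, and (13) gives $u_q=O(N^{-2})$.

### Proof of Theorem 3

Apply Lemma 6 to the combined batches of all terminals, with $\theta=1/\ln t$.

Each pass starts from a state determined by $\Pi_q$, so $K_\tau$ is determined by $(\Pi_q,X)$. Given $(\Pi_q,X)$, the selectors are independent of the signs. By (b), a pair of $K_\tau$ in terminal $a$ is uncovered in that terminal with conditional probability at most $1/t+\delta(a)$.

Each terminal has at most $N^2$ pairs. So the expected number of pairs of $K_\tau$ missed by $C^*$ is at most
$$\frac{4kpS}{\theta t}+N^2R_qu_q .$$
Summed over the $P=O(\log t)$ batches, this is $o(NR_q)$. By Markov's inequality and Lemma 6, with probability $1-o(1)$ the output is invalid or has size at most $|C^*|+o(NR_q)$.

Combining this with (11) and $\mu(G)\le m_0$, the ratio achieved is at most
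$$1-\frac{2/3-21/M}{4/3+2/M}\prod_{i=1}^{q}\frac{r_i}{2N_i-r_i}+o(1).$$
For large $M$ and small $\gamma$, this is below $1-\frac1{2\cdot3^{p-1}}+\varepsilon$. Averaging over the random bits extends the bound to randomized algorithms. ∎

## References

1. J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, J. Zhang. On graph problems in a semi-streaming model. *Theoretical Computer Science*, 2005.
2. A. Goel, M. Kapralov, S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.
3. M. Kapralov. Better bounds for matchings in the streaming model. SODA 2013.
4. M. Kapralov. Space lower bounds for approximating maximum matching in the edge arrival model. SODA 2021.
5. S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass I: A new framework for lower bounds via blueprints. arXiv:2607.14644, 2026.
6. S. Assadi, M. Jiang, M. Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.
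7. S. Assadi, S. Behnezhad, S. Khanna, H. Li. On regularity lemma and barriers in streaming and dynamic matching. STOC 2023.
8. C. Konrad, K. Naidu. An unconditional lower bound for two-pass streaming algorithms for maximum matching approximation. SODA 2024.
9. Y. P. Liu, K. Naidu, H.-A. Nguyen, J. Sundaresan. An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.
10. E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
11. A. Bernstein. Improved bounds for matching in random-order streams. ICALP 2020.
12. R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. UC Berkeley technical report, 2007.
13. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
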